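\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\begin{document}

\title{Explicit restricted isometries in $\ell_p$ for every $1<p<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $m\times n$ matrix has the $\ell_p$ restricted isometry property if it nearly preserves the $\ell_p$ norm of every $k$-sparse vector. For $1<p<2$, Allen-Zhu, Gelashvili and Razenshteyn showed that random sparse matrices have this property with about $k^p$ rows, and that the exponent $p$ cannot be lowered. We give a deterministic polynomial-time construction with $k^{p+\alpha}(\log n)^{O(1)}$ rows for every $\alpha>0$. When $1/(p-1)$ is an integer, one may take $\alpha=0$. A second construction has $O(k(n/k)^{p-1+\alpha})$ rows. It yields explicit restricted isometries of linear order with any constant compression ratio for all $1<p<2$, which Guruswami, Manohar and Mosheiff had obtained for $p$ below an absolute constant $p_0<2$. Both constructions produce scaled $0/1$ matrices, and both allow stable sparse recovery by $\ell_1$-minimization.
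\end{abstract}

\maketitle

\section{Introduction}

\subsection{Restricted isometries in $\ell_p$}
In sparse recovery one observes $Ax+e$, where $A\in\R^{m\times n}$ is known, $e$ is noise, and $x\in\R^n$ is close to a vector with at most $k$ nonzero entries. Suppose that the noise and the recovery error are both measured in $\ell_p$. The relevant property of $A$ is then the following one.

\begin{defi}
A matrix $A\in\R^{m\times n}$ satisfies \emph{RIP-$p$ of order $k$ with constant $\delta$} if
\[
(1-\delta)\|x\|_p\le\|Ax\|_p\le(1+\delta)\|x\|_p
\]
for all $k$-sparse $x\in\R^n$.
\end{defi}

The case $p=2$ was introduced by Cand\`es and Tao \cite{CT}, and the case $p=1$ by Berinde, Gilbert, Indyk, Karloff and Strauss \cite{BGIKS}. In both cases suitable random matrices with $O(k\log(en/k))$ rows have the property.

Allen-Zhu, Gelashvili and Razenshteyn \cite{AGR} found that the exponents in between behave differently. For fixed $1<p<2$ and fixed $\delta$, a random sparse matrix satisfies RIP-$p$ with $k^p$ rows and $k^{p-1}$ nonzero entries per column, up to logarithmic factors. Conversely, they proved that $\Omega(k^p)$ rows are necessary for any matrix, provided that $k\le\sqrt n$. At the other end of the range, Guruswami, Manohar and Mosheiff \cite{GMM} showed that random signed biregular matrices of bounded degree satisfy RIP-$p$ of order $\Omega(n)$, for every $p<2$ and every fixed ratio $m/n$.

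\subsection{Explicit constructions}
A construction is \emph{explicit} if a deterministic algorithm outputs the matrix in polynomial time. For $p=2$, coherence estimates give about $k^2$ rows \cite{DeVore}. This bound has been improved in \cite{BDFKK,KM}. For $p=1$, the expanders of Guruswami, Umans and Vadhan \cite{GUV} and the criterion of \cite{BGIKS} give $k^{1+\alpha}(\log n)^{O(1)}$ rows for every $\alpha>0$.

Less is known for fixed $1<p<2$. Binary matrices of small coherence still work, with about $k^2$ rows. The analysis in \cite{AGR} uses expanders whose expansion error is polynomially small in $k$. The explicit expanders of \cite{GUV,KT} reach such an error only with polynomially more right vertices than a random graph needs. To our knowledge, no explicit construction has approached the exponent $p$.

For $k$ proportional to $n$, explicit RIP-$p$ matrices were obtained in \cite{GMM} from the lossless expanders of \cite{CRVW}, but only for $p<p_0$, where $p_0\in(1,2)$ is an absolute constant. The restriction arises because these expanders have error $d^{-\tau}$ at degree $d$ for some $\tau<1$, whereas random graphs have error about $1/d$. Karnin's construction \cite{Karnin} covers all $p<2$, but it gives only the weaker conclusion that the kernel is $\ell_p$-spread. The later constant-degree expanders of \cite{CRT23,Golowich} are not known to reach error $d^{-1+o(1)}$ either.

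\subsection{Our contribution}
We give explicit constructions in both regimes, for the whole interval $1<p<2$. Call $A$ a \emph{binary matrix of weight $d$} if each column has $d$ entries equal to $d^{-1/p}$ and all its other entries are zero.

\begin{theo}\label{th:sparse}
Fix $1<p<2$ and $0<\alpha\le1$. There are a constant $C$ and a deterministic algorithm with the following property. Given $n\ge2$, $1\le k\le n$ and $0<\delta<1$, the algorithm runs in time polynomial in $n/\delta$ and outputs an $m\times n$ binary matrix of weight $d$ that satisfies RIP-$p$ of order $k$ with constant $\delta$, where
\[
m\le Ck^{p+\alpha}\Big(\frac{\log n}{\delta}\Big)^{11/(p-1)},\qquad
d\le Ck^{p-1+\alpha}\Big(\frac{\log n}{\delta}\Big)^{11/(p-1)}.
\]
If $1/(p-1)$ is an integer, the same holds with $\alpha=0$.
\end{theo}

By the lower bound of \cite{AGR}, this number of rows is optimal among all real matrices for $k\le\sqrt n$, up to the factor $k^\alpha(\log n)^{O(1)}$. The next theorem is the stronger one for larger $k$, and it has no logarithmic loss.

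\begin{theo}\label{th:dense}
Fix $1<p<2$ and $0<\alpha\le1$. There are a constant $C$ and a deterministic algorithm, with the same input, running time and RIP-$p$ guarantee as in Theorem~\ref{th:sparse}, whose output is a binary matrix with
\[
m\le C\delta^{-4/(p-1)}\,k\Big(\frac nk\Big)^{p-1+\alpha},\qquad
d\le C\delta^{-4/(p-1)}\Big(\frac nk\Big)^{p-1+\alpha}.
\]
\end{theo}

For $k=\lfloor\gamma n\rfloor$ and $\alpha<2-p$, this gives $m\le C\delta^{-4/(p-1)}\gamma^{2-p-\alpha}n$. Choosing $\gamma$ small removes the threshold $p_0$ of \cite{GMM}.

\begin{coro}
For every $1<p<2$ and all $\delta,\mu\in(0,1)$ there is $\gamma>0$ such that, for all large $n$, there is an explicit binary matrix of bounded weight, with $n$ columns and at most $\mu n$ rows, that satisfies RIP-$p$ of order $\lfloor\gamma n\rfloor$ with constant $\delta$.
\end{coro}

The two theorems also give the following recovery guarantee. Here $\sigma_k(x)$ is the $\ell_1$ distance from $x$ to the set of $k$-sparse vectors.

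\begin{coro}\label{co:recovery}
Fix $1<p<2$ and $0<\alpha\le1$. For all $n\ge2$ and $1\le k\le n$ there is an explicit matrix $A$ with
\[
m\le Ck\,\min\{k,n/k\}^{p-1+\alpha}(\log n)^{11/(p-1)}
\]
rows and the following property. If $b=Ax+e$ with $\|e\|_p\le\eta$, then every minimizer $\hat x$ of $\|z\|_1$ subject to $\|Az-b\|_p\le\eta$ satisfies
\[
\|\hat x-x\|_p\le 3k^{1/p-1}\sigma_k(x)+8\eta .
\]
\end{coro}

\begin{remark}\label{re:lower}
Among binary matrices, the exponents in the two theorems are optimal for all $k$. This follows from a counting argument of Chandar's type \cite{Chandar}. Put $\theta=p-1$, and let $A$ be a binary matrix of weight $d$ with $\|Ax\|_p\le2\|x\|_p$ for all $k$-sparse $x$.

Testing on the indicator of a $k$-set and using H\"older's inequality gives $(dk/m)^\theta\le4$. Some row has at least $nd/m$ nonzero entries. Testing on $t=\min\{k,\lceil nd/m\rceil\}$ of them gives $t^\theta\le4d$. If $t=k$, the two inequalities give $m\ge c_pk^p$. Otherwise they give $m\ge c_pk^{1-\theta}n^\theta$. Hence $m\ge c_p\,k\min\{k,n/k\}^{p-1}$.
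\end{remark}

\begin{remark}
The constants and the exponent in the running time depend on $p$ and $\alpha$, and they are large. We do not know how to take $\alpha=0$ in Theorem~\ref{th:dense}, or in Theorem~\ref{th:sparse} for general $p$.
\end{remark}

The proofs do not require expanders of optimal error. We build families of hash functions for which the $p$-th moment of the bucket sizes is bounded, and then remove the remaining collisions with one short hash. The moment bound tolerates a very bad seed, provided that its probability is small enough. The difficulty is that the number of seeds must be almost optimal, so a preliminary reduction of the domain cannot be given random bits of its own. We therefore hash in several stages and select the reduction for each stage by the seeds of the earlier stages. A failure of this reduction may cancel all earlier progress. However, its probability is roughly the reciprocal of the number of earlier seeds, and this pays for the loss.

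\subsection{Notations}
Throughout, $1<p<2$ is fixed and $\theta=p-1$. In statements about running time we assume that the digits of $p$ can be computed efficiently. We write $[n]=\{1,\dots,n\}$, and $\log$ has base $2$. The letter $C$ denotes constants that depend only on the parameters declared fixed.

For a map $h:X\to Z$ between finite sets and $w\in\R_{\ge0}^X$, let $(h_*w)(z)=\sum_{h(x)=z}w(x)$. The \emph{load} of $x\in S\subset X$ under $h$ is $|S\cap h^{-1}(h(x))|$. We set
\[
N(h,S)=\|h_*\one_S\|_p^p=\sum_{x\in S}(\text{load of }x)^\theta .
\]
This quantity does not increase if $S$ is made smaller or the fibers of $h$ are subdivided. By convexity, for disjoint sets $S_1,\dots,S_t$,
\begin{equation}\label{eq:split}
N(h,S_1\cup\dots\cup S_t)\le t^\theta\sum_{i=1}^tN(h,S_i).
\end{equation}
A family $\cH$ of maps may contain repetitions, and $\E_h$ is the uniform average over it. We call $\cH$ \emph{$(k,\Lambda)$-bounded} if
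\[
\E_h\|h_*w\|_p^p\le\Lambda\|w\|_p^p\quad\text{for all $k$-sparse }w\ge0 .
\]
We call it \emph{$(k,L)$-bounded on sets} if $\E_hN(h,S)\le L|S|$ whenever $|S|\le k$.

\subsection{Organization}
Section~2 reduces the problem to the construction of bounded families and provides two building blocks. Theorem~\ref{th:sparse} is proved in Section~3 and Theorem~\ref{th:dense} in Section~4. Section~5 treats sparse recovery.

\section{Preliminaries and Lemmas}

We first pass from sets to weights.

\begin{lem}\label{le:weights}
Let $\cH$ be $(k,L)$-bounded on sets. Suppose that $k\le t$, or that all fibers of all $h\in\cH$ have size at most $t$. Then $\cH$ is $(k,16L\lceil\log2t\rceil)$-bounded.
\end{lem}

\begin{proof}
Let $w\ge0$ be $k$-sparse. Put $S_j=\{x:2^{j-1}<w(x)\le2^j\}$ and $\ell=\lceil\log2t\rceil$. Consider a fiber $P$ that meets the support of $w$, and let $j_0$ be the largest $j$ with $P\cap S_j\neq\emptyset$. The fiber contains at most $t$ points of the support. Those lying in sets $S_j$ with $j\le j_0-\ell$ therefore have total weight at most $2^{j_0-1}$. Hence
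\[
\Big(\sum_{x\in P}w(x)\Big)^p\le\Big(2\sum_{j_0-\ell<j\le j_0}2^j|P\cap S_j|\Big)^p
\le2^p\ell^\theta\sum_j2^{jp}|P\cap S_j|^p .
\]
Now sum over $P$, average over $h$, and use $\sum_j2^{jp}|S_j|\le2^p\|w\|_p^p$.
\end{proof}

The next lemma turns a one-sided bound into a restricted isometry. The separation of the largest entry in each bucket from the others goes back to \cite{BGIKS}.

\begin{lem}\label{le:rip}
Let $\cH$ be a $(k,\Lambda)$-bounded family of $D$ maps $[n]\to Z$ whose fibers have size at most $t$, where $t\ge2$. Let $0<\delta<1$. From $\cH$ one can compute a binary matrix of weight $Dq$ with $D|Z|q^2$ rows that satisfies RIP-$p$ of order $k$ with constant $\delta$, where
\[
q\le C(\Lambda\delta^{-p})^{1/\theta}\log t .
\]
The running time is polynomial in the size of the matrix.
\end{lem}

\begin{proof}
Put $\varepsilon=\delta/2$ and $\lambda=(\varepsilon^p/\Lambda)^{1/\theta}$. Choose a prime $q\ge\lambda^{-1}\log t$ of the stated size. For each $h$, number the elements of each fiber of $h$ starting from $0$. Let $P_{h,i}\in\F_q[Y]$ have as its coefficients the binary digits of the number given to $i$. If $i\ne j$ and $h(i)=h(j)$, then $P_{h,i}(y)=P_{h,j}(y)$ for at most $\lambda q$ values $y\in\F_q$.

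Index the rows of $A$ by $(h,y,z,v)\in\cH\times\F_q\times Z\times\F_q$. Put $(Dq)^{-1/p}$ in column $i$ when $h(i)=z$ and $P_{h,i}(y)=v$, and put $0$ otherwise. For each $(h,y)$, the rows divide $[n]$ into buckets. Write $i\sim j$ if $i$ and $j$ lie in the same bucket.

Let $x$ be $k$-sparse and $w_i=|x_i|$. In each nonempty bucket choose a \emph{leader} at which $w$ is largest, and call the other elements \emph{followers}. Write $Ax=a+b$, where $a$ collects the contributions of the leaders and $b$ those of the followers. Define
\[
R=\E_{h,y}\sum_{\text{buckets}}\Big(\sum_{\text{followers }j}w_j\Big)^p .
\]
Then $\|b\|_p^p\le R$ and $\|x\|_p^p-R\le\|a\|_p^p\le\|x\|_p^p$. For every $i$, the total weight of the followers in the bucket of $i$ is at most $\sum_{j\sim i,\,j\ne i}w_j$. Applying Jensen's inequality to the average over $y$, we get
\[
R\le\E_{h,y}\sum_iw_i\Big(\sum_{j\sim i,\,j\ne i}w_j\Big)^\theta
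\le\E_h\sum_iw_i\big(\lambda\,(h_*w)(h(i))\big)^\theta
=\lambda^\theta\,\E_h\|h_*w\|_p^p\le\varepsilon^p\|x\|_p^p .
\]
Since $(1-\varepsilon^p)^{1/p}\ge1-\varepsilon$, it follows that $(1-2\varepsilon)\|x\|_p\le\|Ax\|_p\le(1+\varepsilon)\|x\|_p$.
\end{proof}

The first building block has nearly optimal parameters, but it takes exponential time to find. It will be used only on domains of constant or logarithmic size.

\begin{lem}\label{le:gadget}
Let $f,B,d$ be positive integers with $\min\{f,B\}^\theta\le d\le f$. In deterministic time $2^{O(fB)}$ one can find a family of $d$ maps $[fB]\to[2B]$, with fibers of size at most $f$, that is $(B,C_0\log^2(2f))$-bounded. Here $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
Put $\kappa=11+\lceil\log f\rceil$, and let $g_1,\dots,g_d:[fB]\to[B]$ be independent uniformly random maps. For $S\subset[fB]$ and $T\subset[d]\times[B]$, let $I(S,T)$ count the pairs $(x,y)\in S\times[d]$ with $(y,g_y(x))\in T$. We look for maps such that
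\begin{equation}\label{eq:edge}
I(S,T)<\kappa(|S|+|T|)\quad\text{for all nonempty $S,T$ with }|S|\le B .
\end{equation}
Let $|S|=u$, $|T|=v$ and $u_0=\min\{u,v\}\le B$. The variable $I(S,T)$ is a sum of independent indicators and has mean $uv/B$. Since $\kappa>4e$, Chernoff's bound shows that \eqref{eq:edge} fails for $(S,T)$ with probability at most
\[
\Big(\frac{e\,uv}{\kappa B(u+v)}\Big)^{\kappa(u+v)}\le\Big(\frac{u_0}{4B}\Big)^{\kappa(u+v)} .
\]
There are at most $(efB/u_0)^{u+v}$ pairs of these sizes. The expected number of violated pairs is therefore at most $\sum_{u,v\ge1}(ef4^{-\kappa})^{u+v}<1$.

There are at most $4^{fB}$ pairs in all. Once some values $g_y(x)$ have been fixed, the conditional probability that a given pair is violated can be computed exactly by dynamic programming. The method of conditional expectations thus finds maps satisfying \eqref{eq:edge} in time $2^{O(fB)}$.

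Let $|S|\le B$, and let $T$ consist of the pairs $(y,z)$ with $|S\cap g_y^{-1}(z)|\ge2\kappa$. Then $I(S,T)\ge2\kappa|T|$, so \eqref{eq:edge} gives $I(S,T)\le2\kappa|S|$. Now cut every fiber of every $g_y$ into as few pieces of size at most $f$ as possible. Each new map $g_y'$ has at most $2B$ fibers, and
\[
\frac1d\sum_yN(g'_y,S)\le(2\kappa)^\theta|S|+\frac{2\kappa|S|\min\{f,B\}^\theta}{d}\le4\kappa|S| .
\]
Lemma~\ref{le:weights} with $t=f$ completes the proof.
\end{proof}

The second building block is the multiplicity code. Kalev and Ta-Shma \cite{KT} proved that it defines a lossless expander. We need a bound on incidences, which we obtain by their interpolation argument. For a polynomial $P\in\F_q[Y]$ and $y\in\F_q$, put
\[
J^s_y(P)=\big(P(y),P'(y),\dots,P^{(s-1)}(y)\big)\in\F_q^s .
\]

\begin{lem}\label{le:jets}
Let $s,\nu\ge1$, let $q\ge\nu$ be prime, and let $S$ be a set of polynomials over $\F_q$ of degree less than $\nu$. For $t\ge2$, the number of pairs $(P,y)\in S\times\F_q$ such that $P$ has load at least $t$ under $J^s_y$ is at most
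\[
\big(2(s+1)\nu|S|\big)^{1+1/s}\,t^{-1/s}.
\]
\end{lem}

\begin{proof}
Let $I>0$ be the number of these pairs, and let $T\subset\F_q^{s+1}$ be the set of the corresponding points $(y,J^s_y(P))$. Then $|T|\le I/t$. Put $E=\lfloor(s+1)|T|^{1/(s+1)}\rfloor$. We claim that
\begin{equation}\label{eq:incidence}
I\le\nu E|S|+|T| .
\end{equation}
This implies $I/2\le(s+1)\nu|S|(I/t)^{1/(s+1)}$, which is the assertion.

If $E\ge q$, then \eqref{eq:incidence} follows from $I\le q|S|$. So assume $E<q$. Since $\binom{E+s+1}{s+1}>|T|$, some nonzero $Q_0\in\F_q[Y,Z_0,\dots,Z_{s-1}]$ of degree at most $E$ vanishes on $T$. As long as $Q_j$ involves one of the variables $Z_i$, let $Q_{j+1}$ be its partial derivative with respect to the one of largest index. This derivative is nonzero because $E<q$. The sequence therefore ends with a nonzero polynomial in $Y$ alone.

Write $Q_j[P]=Q_j(Y,P,\dots,P^{(s-1)})$, a polynomial of degree at most $\nu E$. Let $j(P)$ be the least $j$ with $Q_j[P]\ne0$. Discard the pairs $(P,y)$ with $Q_{j(P)}[P](y)=0$. There are at most $\nu E|S|$ of them.

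Let $(P,y)$ be a remaining pair, with point $\xi\in T$. Then $j(P)$ is the least $j$ with $Q_j(\xi)\ne0$. It is therefore positive and determined by $\xi$. Put $Q=Q_{j(P)-1}$, and let $Z_i$ be the variable of largest index in $Q$. We have $Q[P]=0$ and $(\partial Q/\partial Z_i)(\xi)\ne0$. Differentiating the identity $Q[P]=0$ a total of $l\ge1$ times expresses
\[
\frac{\partial Q}{\partial Z_i}[P]\cdot P^{(i+l)}
\]
as a polynomial in $Y,P,\dots,P^{(i+l-1)}$ that depends only on $Q$ and $l$. By induction, $\xi$ determines all derivatives of $P$ at $y$. Since $\deg P<q$, it determines $P$. Thus at most $|T|$ pairs remain, and \eqref{eq:incidence} follows.
\end{proof}

\section{Proof of Theorem \ref{th:sparse}}

We first treat inputs whose length is a constant multiple of the output length. Each output symbol will be a function of a few input symbols, selected by an expander graph. Maps of this shape appear in \cite{Goldreich}, and related local constructions are used for extractors \cite{Trevisan}. Here every output symbol has its own seed.

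\begin{prop}\label{pr:inner}
Fix an integer $R\ge1$ and $0<\beta\le1$. For every integer $\ell\ge1$ there is a family of $D$ maps from $\{0,1\}^{R\ell}$ to a set of size at most $C2^{(1+\beta)\ell}$, each computable in time polynomial in $\ell$, such that
\[
2^{\theta\ell}\le D\le C2^{(\theta+\beta)\ell}
\]
and, for all $S\subset\{0,1\}^{R\ell}$,
\begin{equation}\label{eq:inner}
\E_hN(h,S)\le C2^{\beta\ell}\big(|S|+2^{-\theta\ell}|S|^p\big).
\end{equation}
\end{prop}

\begin{proof}
Put $\eta=\beta/(2R+4)$. There is $\Delta=\Delta(\eta)\ge2$ such that for every $a$ one can compute sets $W_1,\dots,W_a\subset[a]$ of size at most $\Delta$ with
\begin{equation}\label{eq:cover}
\Big|\bigcup_{j\in J}W_j\Big|\ge(1-\eta)a\quad\text{whenever }|J|\ge\eta a .
\end{equation}
For bounded $a$, take $W_j=[a]$. For large $a$, take the neighborhoods in an explicit regular graph of constant degree on $[a]$ whose nontrivial normalized eigenvalues are at most $\eta$ in absolute value \cite{Alon}. If there is no edge between $J$ and $J'$, the expander mixing lemma gives $|J||J'|\le\eta^2a^2$, and \eqref{eq:cover} follows.

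For an integer $b$, put $\Gamma=4C_0(\Delta Rb)^2$ and $G=2(\Gamma+1)$. Fix $b$ so large that $\beta b\ge1$ and $\log G\le\beta b/2$. Put $B=2^b$. Lemma~\ref{le:gadget} with $f=2^{(\Delta R-1)b}$ gives $\lceil B^\theta\rceil$ maps
\[
g_z:\{0,1\}^{\Delta Rb}\to[2B]
\]
that form a $(B,\Gamma/4)$-bounded family. If $w\ge0$ satisfies $\|w\|_1\le u$ and $\|w\|_\infty\le u/B$, then
\begin{equation}\label{eq:light}
\E_z\|(g_z)_*w\|_p^p\le\Gamma B^{-\theta}u^p .
\end{equation}
To see this, sort the entries of $w$ in decreasing order and cut them into blocks $w_1,w_2,\dots$ of $B$ entries, as in \cite{CRT}. Then $\|w_1\|_p\le B^{1/p-1}u$ and $\|w_{i+1}\|_p\le B^{1/p-1}\|w_i\|_1$. Thus $\sum_i\|w_i\|_p\le2B^{1/p-1}u$, and Minkowski's inequality gives \eqref{eq:light}.

Let $a=\lceil\ell/b\rceil$. After padding with zeros, regard the input $x$ as a string of $a$ symbols of $Rb$ bits each. Let $x_{W_j}$ be its restriction to $W_j$, padded to $\Delta$ symbols. For independent seeds $z_1,\dots,z_a$, define
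\[
h(x)=\big(g_{z_1}(x_{W_1}),\dots,g_{z_a}(x_{W_a})\big).
\]
There are $D=\lceil B^\theta\rceil^a$ maps and $(2B)^a$ possible values. Both numbers obey the stated bounds.

Let $h_{>j}$ consist of the last $a-j$ coordinates of $h$, and put
\[
\Psi_j(S)=\E\,N(h_{>j},S),\qquad E=\lceil\eta a\rceil,\qquad Q=2^{\eta aRb}.
\]
We claim the following. If $J\subset[j]$, $|J|\le E$, and $x_{W_i}$ is constant on $S$ for each $i\in J$, then
\begin{equation}\label{eq:claim}
\Psi_j(S)\le G^{a-j}B^{2(E-|J|)}\big(Q|S|+B^{-\theta(a-j)}|S|^p\big).
\end{equation}

Suppose that the claim holds. Take $j=0$, $J=\emptyset$ and $|S|\le2^\ell\le B^a$. Then
\[
\E_hN(h,S)\le2G^aB^{2E}Q\,|S|\le2^{1+2b+\beta ab}|S|\le C2^{\beta\ell}|S| .
\]
A general set $S$ splits into $\lceil|S|2^{-\ell}\rceil$ sets of size at most $2^\ell$, and \eqref{eq:split} then gives \eqref{eq:inner}.

We prove \eqref{eq:claim} by downward induction on $j$. The trivial bound $\Psi_j(S)\le|S|^p$ settles the case $j=a$. It also settles the case $|J|=E$, because then $|S|\le Q$ by \eqref{eq:cover}. So let $j<a$ and $|J|<E$, and let $M$ be the right side of \eqref{eq:claim} divided by $G$.

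Call a value of $x_{W_{j+1}}$ \emph{frequent} if more than $|S|/B$ elements of $S$ take it. Let $S_1,\dots,S_t$ be the subsets of $S$ that correspond to the frequent values, so that $t<B$. Let $S_0$ be the rest of $S$.

For $i\ge1$, the string $x_{W_{j+1}}$ is constant on $S_i$. Hence $\Psi_j(S_i)=\Psi_{j+1}(S_i)$, and the induction hypothesis applies with $J\cup\{j+1\}$. By \eqref{eq:split},
\[
\Psi_j(S\setminus S_0)\le B^\theta G^{a-j-1}B^{2(E-|J|-1)}\big(Q|S|+B^{-\theta(a-j-1)}|S|^p\big)\le M .
\]
For $S_0$, let $w$ count how often each value of $x_{W_{j+1}}$ occurs in $S_0$. Then \eqref{eq:light} applies with $u=|S|$. Fix $z_{j+1}$, divide $S_0$ according to coordinate $j+1$ of $h$, and apply the induction hypothesis with $J$ to each part. Averaging over $z_{j+1}$ gives
\[
\Psi_j(S_0)\le G^{a-j-1}B^{2(E-|J|)}\big(Q|S|+B^{-\theta(a-j-1)}\,\E_z\|(g_z)_*w\|_p^p\big)\le\Gamma M .
\]
One more use of \eqref{eq:split} yields $\Psi_j(S)\le2(\Gamma+1)M=GM$, which is \eqref{eq:claim}.
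\end{proof}

We now allow inputs of arbitrary length.

\begin{proof}[Proof of Theorem \ref{th:sparse}]
Put $\nu=\lceil\log n\rceil$. Using binary digits as coefficients, we identify $[n]$ with a set of polynomials of degree less than $\nu$ over any prime field.

First let $\alpha>0$, and put $r=\lceil8/(\theta\alpha)\rceil$. We may assume that $k\ge\nu$ and that $k$ exceeds a constant of our choice. This multiplies $k$ by at most $C\nu$, which we account for at the end. Put $\ell=\lceil(\log k)/r\rceil$, so that $k\le2^{r\ell}$ and $2^\ell\le2k^{1/r}$.

Let $(g_y)_{y\in[D]}$ be the family of Proposition~\ref{pr:inner} for $R=3r^2$ and $\beta=1/r$. Let $L=C2^{\ell/r}\ge1$ be the factor in \eqref{eq:inner}. Since $k$ is large, $D\le2^{2\ell}$. Let $q$ be the least prime with $q\ge\max\{D^r,\nu\}$. Then $q\le2^{2r\ell+1}$, so $\F_q^r$ can be encoded injectively in $\{0,1\}^{R\ell}$. For $1\le i\le r$, fix an injection $\iota_i:[D]^{i-1}\to\F_q$.

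For a seed $(y_1,\dots,y_r)\in[D]^r$, define
\[
\pi_i=J^r_{\iota_i(y_1,\dots,y_{i-1})},\qquad h_i=g_{y_i}\circ\pi_i,\qquad h=(h_1,\dots,h_r).
\]
This is a family of at most $Ck^{\theta+1/r}$ maps into a set of size at most $Ck^{1+1/r}$.

Fix $S\subset[n]$ with $|S|\le k$. Put $S_0=S$. For $i\ge1$, let $S_i$ be the set of elements of $S$ that have load at least $2$ under $\pi_i$, where loads are taken in the fixed set $S$. The set $S_i$ depends only on $y_1,\dots,y_{i-1}$. The point at which $\pi_i$ evaluates is uniform on $D^{i-1}$ elements of $\F_q$. So Lemma~\ref{le:jets} gives
\begin{equation}\label{eq:failure}
\E|S_i|\le\frac{C\nu^2k^{1/r}|S|}{D^{i-1}}\le C\nu^2k^{1/r}2^{-\theta\ell(i-1)}|S|\qquad(1\le i\le r).
\end{equation}

Let $0\le i\le r$ and $h_{>i}=(h_{i+1},\dots,h_r)$. We claim that for fixed $y_1,\dots,y_i$ and every $U\subset S$,
\begin{equation}\label{eq:later}
\E_{y_{i+1},\dots,y_r}N\Big(h_{>i},\,U\setminus\bigcup_{j>i}S_j\Big)\le(2L)^{r-i}\big(|U|+2^{-\theta\ell(r-i)}|U|^p\big).
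\end{equation}
This is clear for $i=r$. For $i<r$, the fixed seeds determine both $\pi_{i+1}$ and $U'=U\setminus S_{i+1}$, and $\pi_{i+1}$ is injective on $U'$. Let $U'_z$ be the intersections of $U'$ with the fibers of $h_{i+1}$. By \eqref{eq:inner},
\[
\E_{y_{i+1}}\sum_z|U'_z|^p\le L\big(|U|+2^{-\theta\ell}|U|^p\big).
\]
Apply the case $i+1$ of \eqref{eq:later} to each $U'_z$. The left side of \eqref{eq:later} is then at most
\[
(2L)^{r-i-1}\Big(|U|+2^{-\theta\ell(r-i-1)}L\big(|U|+2^{-\theta\ell}|U|^p\big)\Big),
\]
which proves the claim by downward induction.

For each seed, the sets $S_i\setminus\bigcup_{j>i}S_j$ with $0\le i\le r$ partition $S$. We apply \eqref{eq:split} to this partition, drop the first $i$ coordinates of $h$ on the $i$-th part, and use \eqref{eq:later} with $U=S_i$. Since $|S_i|^\theta\le2^{\theta\ell r}$, we obtain
\[
\E\,N(h,S)\le2(r+1)(2L)^r\sum_{i=0}^r2^{\theta\ell i}\,\E|S_i|\le C\nu^2k^{3/r}|S| .
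\]
The last step uses \eqref{eq:failure}, together with $(2L)^r\le Ck^{1/r}$ and $2^{\theta\ell}\le2k^{1/r}$.

By Lemma~\ref{le:weights}, the family is $(k,C\nu^3k^{3/r})$-bounded. Lemma~\ref{le:rip} with $t=n$ now gives a matrix with
\[
m\le Ck^{p+\frac2r+\frac6{r\theta}}\,\nu^{2+\frac6\theta}\,\delta^{-\frac{2p}\theta},\qquad
d\le Ck^{\theta+\frac1r+\frac3{r\theta}}\,\nu^{1+\frac3\theta}\,\delta^{-\frac p\theta}.
\]
We have $2/r+6/(r\theta)\le\alpha$. The initial enlargement of $k$ costs at most a factor $C\nu^3$, and $5+6/\theta\le11/\theta$. This proves the stated bounds. Every step takes time polynomial in $n/\delta$.

Finally, let $\alpha=0$ and $\theta=1/s$ for an integer $s\ge2$. Let $q$ be the least prime with $q\ge\max\{k^{1/s},\nu\}$, so that $q\le4k^{1/s}\nu$. Use the $q$ maps $J^s_y:[n]\to\F_q^s$. For $|S|\le k$, group the loads into the ranges $[t,2t)$ with $t=2,4,\dots$ and $t\le k$. Lemma~\ref{le:jets} gives
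\[
\E_yN(J^s_y,S)\le|S|+\frac1q\sum_t(2t)^\theta\big(2(s+1)\nu|S|\big)^pt^{-\theta}\le C\nu^3|S| .
\]
The family is therefore $(k,C\nu^4)$-bounded. Lemma~\ref{le:rip} yields
\[
m\le Ck^p\nu^{9s+3}\delta^{-2s-2},\qquad d\le Ck^\theta\nu^{4s+2}\delta^{-s-1}.
\]
Since $9s+3\le11s$, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{th:dense}}

In this section we start from singletons and merge buckets, and we identify a map with the partition into its fibers. Each merge applies Lemma~\ref{le:gadget} inside windows of logarithmic size. Placing a small optimal object on a spectral expander is a familiar device \cite{CRVW,CRT23,Golowich}. In our setting the windows have to be unions of the buckets already formed, so they must be computed anew at each stage.

We compute them with a matrix pessimistic estimator, in the manner of Wigderson and Xiao \cite{WX}. We use the following consequence of Lieb's concavity theorem.

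\begin{prop}[{\cite[Corollary 3.3]{Tropp}}]\label{pr:lieb}
If $H$ is a fixed symmetric matrix and $X$ is a random symmetric matrix, then $\E\tr\exp(H+X)\le\tr\exp(H+\ln\E e^X)$.
\end{prop}

\begin{lem}\label{le:windows}
Fix positive integers $D,s$ and a rational $0<\eta\le1/s$. Let $n$ be sufficiently large, and put $M=\lfloor\eta^2n/(16s^2\log n)\rfloor$. Let $\cK_1,\dots,\cK_D$ be partitions of $[n]$ into classes of size at most $s$. In deterministic polynomial time one can find maps $\varphi_y:[n]\to[M]$, with $\varphi_y$ constant on each class of $\cK_y$, such that:
\begin{enumerate}
\item[(i)] each fiber of $\varphi_y$ contains at most $2|\cK_y|/M$ classes of $\cK_y$;
\item[(ii)] for $y\ne y'$ and all $I,J\subset[M]$,
\[
|\varphi_y^{-1}(I)\cap\varphi_{y'}^{-1}(J)|\le\frac{\eta n}{M}\sqrt{|I||J|}+\frac{2sn}{M^2}|I||J| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
We construct the maps one after another. Suppose that $\varphi_{y'}$ has been found for all $y'<y$. By (i), the fibers of these maps have size at most $2sn/M$.

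Give the classes $c\in\cK_y$ independent uniform labels $\varphi_y(c)\in[M]$. Let $e_1,\dots,e_M$ be the standard basis of $\R^M$, and put
\[
u_c=e_{\varphi_y(c)}-\frac1M\one,\qquad v_{c,y'}=\big(|c\cap\varphi_{y'}^{-1}(j)|\big)_{j\in[M]},
\]
\[
X_c=\operatorname{diag}(u_c)\oplus\bigoplus_{y'<y}
\begin{pmatrix}0&u_cv_{c,y'}^T\\ v_{c,y'}u_c^T&0\end{pmatrix}.
\]
These symmetric matrices have dimension at most $2DM$, mean zero and norm at most $s$.

We next bound their variance. We have $\|u_c\|_2\le1$, and both $\E\,u_cu_c^T$ and $\E\operatorname{diag}(u_c)^2$ have norm at most $1/M$. Moreover $\sum_c\|v_{c,y'}\|_2^2\le sn$. The nonnegative symmetric matrix $\sum_cv_{c,y'}v_{c,y'}^T$ has row sums at most $s\cdot2sn/M$. Therefore
\[
\Big\|\sum_c\E X_c^2\Big\|\le V:=\frac{2s^2n}{M}.
\]

Let $\tau=\eta/(4s^2)$. Since $e^x\le1+x+x^2$ on $[-1,1]$, we have $\ln\E e^{\tau X_c}\preceq\tau^2\E X_c^2$. Fix the labels one at a time, and consider
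\[
\Phi=\tr\exp\Big(\tau\sum_{c\text{ labeled}}X_c+\tau^2\sum_{c\text{ unlabeled}}\E X_c^2\Big).
\]
Initially $\Phi\le2DMe^{\tau^2V}$. By Proposition~\ref{pr:lieb} and the monotonicity of the trace exponential, some label for the next class does not increase $\Phi$. We evaluate the $M$ candidates with relative error $1/n$ and take the smallest. This takes polynomial time and increases $\Phi$ by a total factor of at most $e^3$. At the end, for large $n$,
\[
\lambda_{\max}\Big(\sum_cX_c\Big)\le\tau V+\frac{\ln(2e^3DM)}{\tau}\le\frac{\eta n}{2M}+\frac{8s^2\log n}{\eta}\le\frac{\eta n}{M}.
\]

The diagonal block shows that each label is used at most $(|\cK_y|+\eta n)/M$ times. This gives (i), because $\eta n\le n/s\le|\cK_y|$. The other blocks show that $\|\sum_cu_cv_{c,y'}^T\|\le\eta n/M$. This gives (ii), because
\[
|\varphi_y^{-1}(I)\cap\varphi_{y'}^{-1}(J)|=\one_I^T\Big(\sum_cu_cv_{c,y'}^T\Big)\one_J+\frac{|I|}{M}\,|\varphi_{y'}^{-1}(J)| .\qedhere
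\]
\end{proof}

The next proposition compresses the domain by a constant factor with an almost optimal number of seeds.

\begin{prop}\label{pr:step}
For every $\beta>0$ there are constants $F\ge2$, $s_*\ge1$ and $\rho>0$ with the following property. For all $n\ge1/\rho$ one can compute, in deterministic polynomial time, a $(\lfloor\rho n\rfloor,F^\beta)$-bounded family of at most $F^{\theta+\beta}$ maps $[n]\to[\lfloor n/F\rfloor]$ whose fibers have size at most $s_*$.
\end{prop}

\begin{proof}
Fix an integer $r\ge2/\beta$. Let $f\ge16$ be an integer, to be chosen at the end, and put $g=\lceil f^\theta\rceil$ and $\Gamma=C_0\log^2(2f)$. The constant $\rho$ will be small in terms of $r$ and $f$, so $n$ is large.

For $0\le i\le r$ we construct a family of $g^{i+1}$ partitions of $[n]$ such that:
\begin{enumerate}
\item[(a)] every class has size at most $f^i$;
\item[(b)] every partition has at most $n_i=(8/f)^in$ classes;
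\item[(c)] the family is $(\lfloor\rho n\rfloor,(\Gamma+2)^i)$-bounded on sets.
\end{enumerate}
For $i=0$, take $g$ copies of the partition into singletons.

Suppose that $\cK_1,\dots,\cK_D$, with $D=g^{i+1}$, have been constructed at stage $i$. Put
\[
s=f^i,\qquad\zeta=\frac2f\Big(\frac8f\Big)^i,\qquad\eta=\min\Big\{\frac1s,\frac{\zeta}{2D^2}\Big\},
\]
and apply Lemma~\ref{le:windows}. We call the fibers of $\varphi_y$ the \emph{$y$-windows}. Let $B=\lceil\zeta n/M\rceil$. For large $n$ we have $B\le2\zeta n/M=O(\log n)$. By (i), a $y$-window contains at most $2n_i/M\le fB$ classes of $\cK_y$. Number them by distinct elements of $[fB]$.

Lemma~\ref{le:gadget} gives, in time polynomial in $n$, a $(B,\Gamma)$-bounded family of $g$ maps $\psi_z:[fB]\to[2B]$. Define $\cK_{y,z}$ by merging, inside each $y$-window, those classes of $\cK_y$ whose numbers have the same image under $\psi_z$. A new class is a union of at most $f$ old ones. There are at most $2BM\le4\zeta n=n_{i+1}$ new classes. So (a) and (b) hold at stage $i+1$.

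To check (c), let $|S|\le\rho n$. Call a window \emph{heavy} if it contains more than $B$ elements of $S$. Let $S_y$ be the part of $S$ that lies in heavy $y$-windows. For each $y$ there are at most $|S|/B\le|S|M/(\zeta n)$ heavy $y$-windows. By (ii), for $y\ne y'$,
\[
|S_y\cap S_{y'}|\le\Big(\frac\eta\zeta+\frac{2s\rho}{\zeta^2}\Big)|S|\le\frac{|S|}{D^2},
\]
provided that $\rho\le\zeta^2/(4sD^2)$. Bonferroni's inequality now gives
\begin{equation}\label{eq:heavy}
\sum_y|S_y|\le|S|+\sum_{y<y'}|S_y\cap S_{y'}|\le2|S| .
\end{equation}

In a $y$-window that is not heavy, at most $B$ classes meet $S$. The bound for the maps $\psi_z$ thus applies to the vector that records $|c\cap S|$ for the classes $c$ in this window. In heavy windows we use only that the new loads are at most $f^{i+1}$. It follows that
\[
\E_zN(\cK_{y,z},S)\le\Gamma N(\cK_y,S)+f^{(i+1)\theta}|S_y| .
\]
Average over $y$, and use \eqref{eq:heavy} and $D\ge f^{(i+1)\theta}$. We obtain
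\[
\E_{y,z}N(\cK_{y,z},S)\le\big(\Gamma(\Gamma+2)^i+2\big)|S|\le(\Gamma+2)^{i+1}|S| ,
\]
which is (c). Only $r$ stages occur, so one positive $\rho$ meets all the conditions above.

Take the family at stage $r$, with $F=(f/8)^r$ and $s_*=f^r$. By Lemma~\ref{le:weights}, it is $(\lfloor\rho n\rfloor,\Lambda)$-bounded with
\[
\Lambda=16(\Gamma+2)^r\lceil\log(2f^r)\rceil .
\]
It has at most $(2f^\theta)^{r+1}$ members, and $\theta(r+1)<r(\theta+\beta)$. Since $r$ is fixed and $\Gamma=C_0\log^2(2f)$, a sufficiently large $f$ gives both $\Lambda\le F^\beta$ and $(2f^\theta)^{r+1}\le F^{\theta+\beta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dense}]
Use Proposition~\ref{pr:step} with $\beta=\alpha\theta/4$. Put $N_0=n$. As long as $\rho N_j\ge k$, let $N_{j+1}=\lfloor N_j/F\rfloor$, and let $\cH_j$ be the family of maps $[N_j]\to[N_{j+1}]$ given by the proposition. The process stops after $J\ge0$ steps, with
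\[
N_J<k/\rho,\qquad F^J\le Fn/k .
\]
Let $\cH$ consist of all compositions $h_{J-1}\circ\dots\circ h_0$ with $h_j\in\cH_j$. If $J=0$, it consists of the identity.

If $w$ is $k$-sparse, then so is $h_*w$ for every map $h$. The bounds for the families $\cH_j$ therefore multiply, and $\cH$ is $(k,(Fn/k)^\beta)$-bounded. It has at most $(Fn/k)^{\theta+\beta}$ members, and its fibers have size at most $s_*^J$.

Apply Lemma~\ref{le:rip} with $t=2s_*^J$. The prime in that lemma satisfies
\[
q\le C\delta^{-p/\theta}(n/k)^{\beta/\theta}\log(2n/k).
\]
The resulting matrix has $m\le Ck(n/k)^{\theta+\beta}q^2$ and $d\le C(n/k)^{\theta+\beta}q$. Since $\beta+2\beta/\theta\le3\alpha/4$, $\log^2(2n/k)\le C(n/k)^{\alpha/4}$ and $2p<4$, these are the required bounds. There are at most $\log n$ families $\cH_j$, each computed in polynomial time, and the matrix has size polynomial in $n/\delta$.
\end{proof}

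\section{Sparse recovery}

The passage from RIP-$p$ to recovery is the argument of Cand\`es, Romberg and Tao \cite{CRT}; see also \cite[Appendix A]{AGR}. We include it to fix the constants.

\begin{proof}[Proof of Corollary \ref{co:recovery}]
Choose an integer $a$ with $a^{1-1/p}\ge4$. Let $A$ satisfy RIP-$p$ of order $\min\{n,(a+1)k\}$ with constant $1/3$. We take it from Theorem~\ref{th:sparse} if $k\le\sqrt n$, and from Theorem~\ref{th:dense} otherwise. It has the stated number of rows.

Put $v=\hat x-x$ and $\sigma=k^{1/p-1}\sigma_k(x)$. Let $T_0$ index the $k$ largest entries of $x$ in absolute value. Divide its complement into blocks $T_1,T_2,\dots$ of size $ak$, the last one possibly smaller, in decreasing order of $|v_i|$. Put $T=T_0\cup T_1$.

Minimality of $\hat x$ gives $\|v_{T_0^c}\|_1\le\|v_{T_0}\|_1+2\sigma_k(x)$. Hence
\[
\sum_{j\ge2}\|v_{T_j}\|_p\le(ak)^{1/p-1}\|v_{T_0^c}\|_1\le\tfrac14\|v_T\|_p+\tfrac12\sigma .
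\]
Since $\|Av\|_p\le2\eta$, the restricted isometry property yields
\[
\tfrac23\|v_T\|_p\le2\eta+\tfrac43\big(\tfrac14\|v_T\|_p+\tfrac12\sigma\big).
\]
Thus $\|v_T\|_p\le6\eta+2\sigma$, and $\|v\|_p\le\frac54\|v_T\|_p+\frac12\sigma\le8\eta+3\sigma$.
\end{proof}

\end{document}
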